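# The hyperkähler Kirwan map, its cokernel and its kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the hyperkähler Kirwan map need not be surjective for a linear action of a connected group, even when the action on the level set is free. We then prove a replacement for Kirwan's theorem. The Kirwan map of every regular conical quotient extends to a surjection whose source has one additional piece for each nonzero nilpotent orbit of the group. For linear actions we determine the source and the kernel. This gives explicit generators and relations for the cohomology of every regular hyperkähler quotient of a cotangent representation of a connected group, together with criteria for the Kirwan map to be surjective.

## 1. Introduction

Cohomology has rational coefficients, and dimensions are complex.

For a regular symplectic quotient of a compact Hamiltonian manifold, the Kirwan map is surjective [Ki], and its kernel is described in [TW] and [JMW]. We study surjectivity and the kernel for hyperkähler quotients.

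### 1.1. Setting

Let $G$ be a connected complex reductive group of dimension $d$ and rank $r$, with Lie algebra $\mathfrak g$ and nilpotent cone $\mathcal N$. Let $M$ be a smooth connected symplectic variety with a Hamiltonian $G$-action, moment map $\mu:M\to\mathfrak g^*$, and a $G$-linearized ample line bundle $\mathcal L$. We assume that $M$ is *conical*, meaning:

- $\mathbb C[M]$ is finitely generated, and $M\to\operatorname{Spec}\mathbb C[M]$ is projective;
- there is a $\mathbb C^*$-action on $(M,\mathcal L)$, commuting with $G$, which grades $\mathbb C[M]$ in nonnegative degrees with $\mathbb C[M]_0=\mathbb C$ and makes $\mu$ homogeneous of positive degree.

Whenever we speak of the quotient, we assume regularity:

**(R)** $G$ acts with finite stabilizers on $\mu^{-1}(0)^{ss}$.

Then $X=\mu^{-1}(0)^{ss}/G$ is an orbifold. The *hyperkähler Kirwan map* is the restriction
$$\kappa:H_G^*(M)\longrightarrow H_G^*(\mu^{-1}(0)^{ss})=H^*(X).$$

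In the *linear case*, $M$ is a symplectic representation, $\mu$ is quadratic, and $\mathcal L$ is given by a character $\theta$. A point $m$ is semistable if and only if $\langle\theta,\lambda\rangle\ge0$ for every cocharacter $\lambda$ such that $\lim_{t\to0}\lambda(t)m$ exists. For stable points the inequality is strict when $\lambda\ne0$. The space $X$ is then the hyperkähler quotient of a quaternionic vector space by a maximal compact subgroup of $G$ [Kin].

### 1.2. Previous results

The surjectivity of $\kappa$ is a long-standing problem [HP, JKK, Ko2, MN1]. In the linear case it was proved for tori by Konno [Ko1, Ko2] and for Nakajima quiver varieties by McGerty and Nevins [MN1]. Davison and Hennecart [DH] extended the quiver theorem to unframed quivers and to BPS cohomology. Approaches for other groups, under additional hypotheses, appear in [JKK, FJKKW, FJMR]. Hausel and Proudfoot [HP] described the kernel of the circle-equivariant map, assuming surjectivity after localization.

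Counterexamples were known for infinite-dimensional quotients and for $M=T^*(SL_n\times\mathbb C^n)$, which is not conical; see [MN2]. To our knowledge the linear case was open, and the image of $\kappa$ had no general description.

### 1.3. Results

**Theorem A.** *Let $G=SL_2\times\mathbb C^*$, let $\theta$ be the second projection, and let*
$$M=T^*\big((\mathbb C^2\otimes\theta)\oplus(\mathbb C^2)^{\oplus n}\big),\qquad n\ge2 .$$
*Then $G$ acts freely on $\mu^{-1}(0)^{ss}$, the quotient $X$ is the cotangent bundle of a smooth quadric of dimension $2n-2$, and $\kappa$ is not surjective in degree $2n-2$.*

The main theorem accounts for all such missing classes. For $\xi\in\mathfrak g$, let $\mu_\xi=\langle\mu,\xi\rangle$ and let $M^\xi$ be the zero set of the vector field of $\xi$. Put
$$\delta(\xi)=\operatorname{codim}M^\xi-2\dim(G\cdot\xi),\qquad a=\min\{\delta(e):0\ne e\in\mathcal N\}.$$
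On $Y=M\times\mathfrak g$ consider the invariant function $f(m,\xi)=\mu_\xi(m)$, and define
$$C=\{(m,\xi)\in Y:\xi\in\mathcal N,\ \operatorname{Re}f\ge0\},\qquad \mathcal H^k(G,M)=H_G^{k+2d}(Y,Y\smallsetminus C).$$
The submanifold $M\times\{0\}\subset C$ gives a Gysin map $\tau:H^k_G(M)\to\mathcal H^k(G,M)$. List the nilpotent orbits $O_i=Ge_i$ in order of nondecreasing dimension, with $e_0=0$.

**Theorem B.** *For every conical $M$ satisfying (R), there is a natural surjection*
$$\hat\kappa:\mathcal H^*(G,M)\longrightarrow H^*(X)\qquad\text{with}\qquad\hat\kappa\circ\tau=\kappa .$$
*The $H_G^*(M)$-module $H^*(X)$ has a finite filtration $\mathsf F_0\subset\mathsf F_1\subset\cdots$ with $\mathsf F_0=\operatorname{im}\kappa$. For $e=e_i$, the degree $k$ part of $\mathsf F_i/\mathsf F_{i-1}$ is a subquotient of*
$$H^{k+2\dim O_i}_{G_e}\big(M,\{\operatorname{Re}\mu_e<0\}\big).$$
*This group vanishes for $k<\delta(e)$. In particular, $\kappa$ is surjective in all degrees less than $a$.*

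In Theorem A we have $a=2n-2$, so the bound is sharp. For a torus, $a=\infty$.

For a cocharacter $\lambda$, let $L_\lambda$ be its centralizer and $P_\lambda$ the parabolic subgroup with Lie algebra $\mathfrak g^{\lambda\ge0}$. Superscripts such as $\lambda\ge0$ denote sums of weight spaces. We also regard $\lambda$ as an element of $\mathfrak g$.

**Theorem C.** *In the linear case:*

1. *$\mathcal H^*(G,M)$ has a filtration with successive quotients $H^{*-\delta(e)}(BG_e;\sigma_e)$, one for each nilpotent orbit. Here $\sigma_e=\det(M/M^e)$ is a character with values $\pm1$, which is trivial if $M=T^*V$. Both $\mathcal H^*(G,M)$ and $H^*(X)$ vanish in odd degrees.*
2. *The kernel of $\hat\kappa$ is the sum, over $\lambda$ with $\langle\theta,\lambda\rangle<0$, of the images of the induction maps*
$$\operatorname{Ind}_\lambda:\mathcal H^{*-\delta(\lambda)}(L_\lambda,M^\lambda)\to\mathcal H^*(G,M)$$
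*defined in §4.*

For $M=T^*V$, where $V$ is any representation, we make this explicit. Let $A=(\mathbb C^*)^2$ scale $V$ and $V^*$ with weights $t_1$ and $t_2$, and put $\hbar=t_1+t_2$. Let $\mathfrak t$ be a Cartan subalgebra, with roots $\Delta$ and Weyl group $W$. Put
$$R=H^*_{G\times A}(M)=\mathbb Q[\mathfrak t]^W[t_1,t_2],\qquad D=\prod_{\alpha\in\Delta}(\alpha-\hbar).$$
For each nilpotent orbit choose an $\mathfrak{sl}_2$-triple $(e,h,e^-)$ such that $\mathfrak t$ contains $h$ and a Cartan subalgebra $\mathfrak t_e$ of the centralizer of the triple. For $F\in R$, define polynomials in $z\in\mathfrak t_e$, $t_1$ and $t_2$ by
$$\rho_e(F)=F\big(z+\tfrac\hbar2h\big),\qquad \varepsilon_e=\det\big(z+\tfrac\hbar2h+t_1\ \big|\ V/V^e\big).$$
Define the ideal
$$J=J(G,V)=\{F\in R:\ \varepsilon_e\text{ divides }\rho_e(F)\text{ for every }e\}.$$
For a cocharacter $\lambda\in\mathfrak t$ and $F\in J(L_\lambda,V^\lambda)$, put
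$$I_\lambda(F)=\sum_{w\in W/W_\lambda}w\left(F\prod_{\beta(\lambda)<0}(t_1+\beta)\prod_{\beta(\lambda)>0}(t_2-\beta)\prod_{\alpha(\lambda)<0}\frac{\alpha-\hbar}{\alpha}\right).$$
Here $\alpha$ runs over the roots and $\beta$ over the weights of $V$, with multiplicity. Let $I$ be the span of all $I_\lambda(F)$ with $\langle\theta,\lambda\rangle<0$.

**Theorem D.** *For $M=T^*V$ we have $I+DR\subset J$, and there is an isomorphism of $R$-modules*
$$H_A^*(X)\cong J/I$$
*which raises cohomological degree by $2|\Delta|$. It identifies the $A$-equivariant Kirwan map $\kappa_A$ with multiplication by $D$. Hence*
$$\ker\kappa_A=\{F\in R:DF\in I\},\qquad\operatorname{coker}\kappa_A\cong J/(I+DR).$$
*Moreover $H^*(X)\cong J/(I+t_1J+t_2J)$, and $\kappa$ is surjective if and only if $J=I+DR$.*

At $\hbar=0$ the class $D$ is, up to sign, the square of the product of the positive roots. That square governs the nonabelian kernel in [JMW].

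Finally, we give criteria that are easy to test. In the linear case, with $G$ not a torus, put
$$b=\min\{\delta(\xi):\xi\in\mathfrak g\text{ is not central and }d\theta(\xi)\neq0\}.$$

**Theorem E.** *In the linear case, with $G$ not a torus:*

1. *We have $a\le b$, and for $k<b$,*
$$(\operatorname{coker}\kappa)^k\cong\bigoplus_{i>0}H^{k-\delta(e_i)}(BG_{e_i};\sigma_{e_i}).$$
*Thus for $M=T^*V$, surjectivity of $\kappa$ forces $a=b$.*
2. *Let $M=T^*V$. Then $\kappa$ is surjective if every nonzero nilpotent $e$ admits a cocharacter $\lambda$ with $\langle\theta,\lambda\rangle\le0$ such that:*
   - *$P_\lambda\cdot e$ is a dense subset of $\mathfrak g^{\lambda>0}$, and $G_e\subset P_\lambda$;*
   - *$\dim V^\lambda=\dim V^e$;*
   - *$H^*(BP_\lambda)\to H^*(BG_e)$ is surjective.*

   *These conditions hold for all Nakajima quiver varieties satisfying (R).*
3. *Let $G$ have semisimple rank one, and let $M=T^*V$ with $M^{ss}\ne\emptyset$. Then $\kappa$ is surjective if and only if some noncentral cocharacter fixes a nonzero vector in every irreducible summand of $V$.*
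4. *Let $G=GL_n$, $\theta=\det$ and $V=(\mathbb C^n\oplus(\mathbb C^n\otimes\det))^{\oplus p}$, with $p\ge n\ge2$. Then $T^*V$ satisfies (R), and $\kappa$ is not surjective in degree $4(p-n+1)$.*

Part 2 recovers the theorem of [MN1] with rational coefficients; that theorem also holds integrally. In part 4 the centre acts on $V$ with positive weights, so surjectivity also fails in the proper moment map setting of [HP].

### 1.4. Sources of the method

Passing from $\mu$ to $f$ is the dimensional reduction of Donaldson–Thomas theory. Decomposing according to the Jordan type of $\xi$ appears in [Ha, SV, Da]. Kirwan surjectivity has versions for Borel–Moore homology [HL2] and for vanishing cycles [DM]. Descriptions of kernels by induction go back to [ES, Br].

For quivers, $\mathcal H$ is a form of the loop-nilpotent cohomological Hall algebra, for which Jindal and Neguț [JN] found generators and a description by divisibility conditions. For general $G$, Gubarevich [Gu] proved a related torsion-freeness theorem and necessary divisibility conditions. Our proofs do not use these results.

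## 2. The counterexample

*Proof of Theorem A.* Let $E=\mathbb C^2$, with basis $b_1,b_2$ and area form $[\ ,\ ]$. Then
$$M=(E\otimes\theta)\oplus(E\otimes\theta^{-1})\oplus(E\otimes\mathbb C^{2n}),$$
where $\mathbb C^{2n}$ carries a nondegenerate symmetric form $(\ ,\ )$. Write a point as $(x,y,u)$ with $u=b_1\otimes u_1+b_2\otimes u_2$. After rescaling the form, the equation $\mu=0$ reads
$$[x,y]=0,\qquad xy+(u_1,u_1)b_1^2+2(u_1,u_2)b_1b_2+(u_2,u_2)b_2^2=0\quad\text{in }\operatorname{Sym}^2E .$$

The $SL_2$-invariant polynomials are generated by brackets. The brackets of positive $\mathbb C^*$-weight are the components of $[x,u]\in\mathbb C^{2n}$. So a point is semistable exactly when $[x,u]\neq0$.

The group $G$ is transitive on the nonzero vectors $x$. The stabilizer of $b_1$ projects isomorphically onto a Borel subgroup $B\subset SL_2$. For $x=b_1$ the conditions become
$$y=-(u_1,u_1)b_1,\qquad(u_1,u_2)=(u_2,u_2)=0,\qquad u_2\ne0 .$$
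The group $B$ acts by $(u_1,u_2)\mapsto(su_1+cu_2,\,s^{-1}u_2)$, and this action is free.

The quotient parametrizes an isotropic line $\ell=\mathbb Cu_2$ together with the vector $u_2\otimes u_1\in\ell\otimes(\ell^\perp/\ell)$. It is therefore $T^*Q$, where $Q\subset\mathbb P^{2n-1}$ is the quadric.

The map $\kappa$ factors through $H^*(BB)$, which has dimension at most one in each degree. But $\dim H^{2n-2}(Q)=2$. ∎

For $n=2$ this presents $T^*(\mathbb P^1\times\mathbb P^1)$ as a hyperkähler quotient of $\mathbb H^6$ by $SU(2)\times U(1)$.

## 3. The extended Kirwan map

From now on $\Gamma$ denotes either $G$ or, when $M=T^*V$, the group $G\times A$. The torus $A$ acts on $\mathfrak g$ with weight $-\hbar$, so that $f$ is $\Gamma$-invariant. When $\Gamma=G$, read $A$ as the trivial group.

For a closed invariant set $C'$ and an invariant subspace $Y'$, write
$$H_\Gamma^*(Y'|C')=H^*_\Gamma(Y',Y'\smallsetminus C').$$
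Put $\mathcal H^k=H_\Gamma^{k+2d}(Y|C)$ and $\Pi=\{\operatorname{Re}f\ge0\}\supset C$.

By (R), all orbits in $\mu^{-1}(0)^{ss}$ have dimension $d$, so they are closed in $M^{ss}$. Thus $\mu^{-1}(0)^{ss}$ lies in the stable locus $M^s$. Also $\mu$ is a submersion along it. Define $\hat\kappa$ as the composite
$$\mathcal H^k\longrightarrow H_\Gamma^{k+2d}(M^s\times\mathfrak g\,|\,\Pi)\cong H_\Gamma^{k+2d}(M^s|\,\mu^{-1}(0))\cong H^k_\Gamma(\mu^{-1}(0)^{ss}).\tag{1}$$
The first map is restriction of pairs. The second is an isomorphism because $\{\operatorname{Re}f<0\}$ fibres over $M\smallsetminus\mu^{-1}(0)$ with open half-spaces as fibres. The third is the Thom isomorphism.

The maps $\tau$ and $\hat\kappa$ are $H_\Gamma^*(M)$-linear. The degree zero class $\hat\kappa\tau(1)$ can be computed on a normal slice to $\mu^{-1}(0)^{ss}$, where $f$ is the pairing on $\mathfrak g^*\times\mathfrak g$. In dual coordinates $(\eta,\xi)$, the middle isomorphism in (1) is restriction to the real subspace $\{\xi=-\bar\eta\}$. This subspace is complementary to $\{\xi=0\}$. So $\hat\kappa\tau(1)=\pm1$, with a sign depending only on $d$. We absorb this sign into $\hat\kappa$ and obtain $\hat\kappa\tau=\kappa$.

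Give $Y$ the linearization pulled back from $M$. The first map in (1) factors as
$$H^*_\Gamma(Y|C)\longrightarrow H^*_\Gamma(Y^{ss}|C)\longrightarrow H_\Gamma^*(M^s\times\mathfrak g\,|\,\Pi).\tag{2}$$
We prove in §4 that the first arrow is surjective, and in §5 that the second is bijective.

## 4. Kirwan's theorem with supports

In this section $Y$ is any smooth $\Gamma$-variety, projective over an affine variety, with a linearized ample line bundle. The set $C$ is any $\Gamma$-invariant subset which is the preimage of a subset of $\operatorname{Spec}\mathbb C[Y]^G$ that is closed in the classical topology. The set $C$ of §1 has this form, since $\mathcal N$ is cut out by invariants.

We use the Kempf–Ness stratification; see [Ki, §§12–13], [HL1, §2.1] and, for the linear case, [Ho]. It is a decomposition $Y=Y^{ss}\sqcup S_1\sqcup\dots\sqcup S_N$ into smooth $\Gamma$-invariant subvarieties, ordered by increasing instability, with the following properties.

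- Each $Y_i=Y^{ss}\cup S_1\cup\dots\cup S_i$ is open.
- For each $i$ there are a cocharacter $\lambda$ and an $L_\lambda\times A$-invariant open set $Z\subset Y^\lambda$ such that $S_i\cong G\times_{P_\lambda}Z^+$, where $Z^+=\{y:\lim_{t\to0}\lambda(t)y\in Z\}$. The limit map $Z^+\to Z$ is a fibration in affine spaces.
- The cocharacter $\lambda$ destabilizes the points of $Z^+$, and it has only negative weights on the normal bundle of $S_i$ along $Z$.
- If $Y$ is a representation linearized by $\theta$, then $\langle\theta,\lambda\rangle<0$, the set $Z$ is the semistable locus of $Y^\lambda$ for a character of $L_\lambda$, and $Y^{\lambda\ge0}\cap Y_i=Z^+$.

Invariant functions take the same value at $y$ and at $\lim_{t\to0}\lambda(t)y$. Hence
$$y\in C\iff\lim_{t\to0}\lambda(t)y\in C\tag{3}$$
whenever the limit exists.

If $Y$ is a representation, the map $\pi:G\times_{P_\lambda}Y^{\lambda\ge0}\to Y$ is proper. Using (3) and the Gysin map of $\pi$, define
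$$\operatorname{Ind}_\lambda:H^*_{L_\lambda\times A}(Y^\lambda|C)\cong H^*_\Gamma\big(G\times_{P_\lambda}Y^{\lambda\ge0}\,\big|\,\pi^{-1}C\big)\xrightarrow{\ \pi_*\ }H^*_\Gamma(Y|C).$$

**Proposition 4.1.** *The restriction $H^*_\Gamma(Y|C)\to H^*_\Gamma(Y^{ss}|C)$ is surjective. If $Y$ is a representation linearized by $\theta$, its kernel is $\sum_{\langle\theta,\lambda\rangle<0}\operatorname{im}\operatorname{Ind}_\lambda$.*

*Proof.* We adapt the argument of Atiyah–Bott and Kirwan. Suppressing degree shifts, consider the Gysin sequence
$$\cdots\to H_\Gamma^*(S_i|C)\xrightarrow{\ j_*\ }H_\Gamma^*(Y_i|C)\to H_\Gamma^*(Y_{i-1}|C)\to\cdots .$$
By (3), $H^*_\Gamma(S_i|C)\cong H^*_{L_\lambda\times A}(Z|C)$.

The central subgroup $\lambda(\mathbb C^*)$ acts trivially on $Z$. Choose a connected subgroup $L'$ such that $\lambda(\mathbb C^*)\times L'\to L_\lambda\times A$ is an isogeny. Then
$$H^*_{L_\lambda\times A}(Z|C)=H^*_{L'}(Z|C)[u].$$
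The map $j^*j_*$ is multiplication by the Euler class of the normal bundle. On each component of $Z$, this class is a polynomial in $u$ whose leading coefficient is a nonzero rational number. So $j_*$ is injective, and every restriction from $Y_i$ to $Y_{i-1}$ is surjective. This proves the first assertion.

Now let $Y$ be a representation. If $\langle\theta,\lambda\rangle<0$, the image of $\pi$ is unstable, so $\operatorname{Ind}_\lambda$ takes values in the kernel.

Conversely, suppose that a class $\eta$ vanishes on $Y_{i-1}$. Then $\eta|_{Y_i}=j_*\zeta$ for some $\zeta\in H^*_{L_\lambda\times A}(Z|C)$. By the first assertion, applied to $L_\lambda$ acting on $Y^\lambda$, the class $\zeta$ extends to a class $\tilde\zeta\in H^*_{L_\lambda\times A}(Y^\lambda|C)$. Over $Y_i$ the map $\pi$ is the inclusion of $S_i$. Hence $\eta-\operatorname{Ind}_\lambda\tilde\zeta$ vanishes on $Y_i$. Induction on $i$ finishes the proof. ∎

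## 5. The semistable locus computes $H^*(X)$

We return to $Y=M\times\mathfrak g$. The idea is that $H^*_\Gamma(Y^{ss}|\Pi)$ depends only on the critical points of $f$ in $Y^{ss}$, and all of these have $\xi=0$. Requiring $\xi$ to be nilpotent therefore loses nothing.

**Lemma 5.1.** *The critical locus of $f$ on $Y^{ss}$ is $\mu^{-1}(0)^{ss}\times\{0\}$.*

*Proof.* A point $(m,\xi)$ is critical exactly when $\mu(m)=0$ and $\xi\in\operatorname{Lie}G_m$. Suppose that $(m,\xi)$ is critical and $m$ is unstable. After conjugation, $m$ lies in the subset $Z^+$ of a Kempf–Ness stratum $G\times_{P_\lambda}Z^+$ of $M$. Then $G_m\subset P_\lambda$, so $\xi\in\mathfrak g^{\lambda\ge0}$. Therefore $\lim_{t\to0}\lambda(t)(m,\xi)$ exists, and $\lambda$ destabilizes $(m,\xi)$.

So a critical point in $Y^{ss}$ has $m\in\mu^{-1}(0)^{ss}$, and then $\xi=0$ by (R). The reverse inclusion is clear. ∎

A *cone over* a variety $S$ is a variety $\operatorname{Spec}_S\bigoplus_{n\ge0}\mathcal A_n$, where the graded algebra is finitely generated and $\mathcal A_0=\mathcal O_S$. It contains $S$ as its vertex section. A bounded below complex of sheaves on a $\mathbb C^*$-variety is *conic* if its cohomology sheaves are locally constant along the $\mathbb R_{>0}$-orbits. Equivariant direct and inverse images preserve this property [KS, §3.7].

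**Lemma 5.2.** *Let $\pi:U\to B$ be a proper $\mathbb C^*$-equivariant morphism to a cone over $S$. Let $U_0\subset U$ be a closed invariant set containing $\pi^{-1}(S)$. For every conic complex $\mathcal F$, the restriction $H^*(U,\mathcal F)\to H^*(U_0,\mathcal F)$ is an isomorphism.*

*Proof.* It suffices to treat $U_0=\pi^{-1}(S)$, since that case can then be applied to both $\mathcal F$ and $\mathcal F|_{U_0}$. By proper base change we may assume $U=B$.

We must show that the direct image of $\mathcal F$ under $B\to S$ maps isomorphically to $\mathcal F|_S$. This is local on $S$, so we may embed $B$ as a closed subset of $S\times\mathbb C^N$, with positive weights on $\mathbb C^N$. A radial homeomorphism of each coordinate makes all the $\mathbb R_{>0}$-weights equal to one. The statement for conic complexes on a vector bundle is [KS, Proposition 3.7.5]. ∎

**Proposition 5.3.** *The second arrow in (2) is an isomorphism.*

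*Proof.* The arrow is induced by an inclusion of $\Gamma$-pairs. By the Leray spectral sequence over $BA$, we may assume $\Gamma=G$.

Let $p:Y^{ss}\to\bar Y$ be the GIT quotient. The variety $\bar Y$ is projective over $\operatorname{Spec}\mathbb C[Y]^G$. The function $f$ descends to $\bar Y$, and $X$ is a closed subset of $\bar Y_0=\{f=0\}$.

Let $\mathcal K$ be the derived direct image on $\bar Y$ of the constant sheaf on the Borel construction of $Y^{ss}$. In any fixed range of degrees we may use a finite-dimensional approximation to $EG$. Put $\mathcal F=R\Gamma_{\{\operatorname{Re}f\ge0\}}\mathcal K$. For open $U\subset\bar Y$,
$$H^*(U,\mathcal F)=H_G^*(p^{-1}U\,|\,\Pi).$$
The complex $\mathcal F$ is conic for the $\mathbb C^*$-action on $M$, for the scaling of $\mathfrak g$, and for their product.

*Step 1: $\mathcal F|_{\bar Y_0}$ is supported on $X$.* Let $z\in\bar Y_0\smallsetminus X$, and let $y$ lie in the closed orbit over $z$. Choose an affine neighbourhood $U$ of $z$ disjoint from $X$. By Lemma 5.1, $df$ has no zero on the smooth affine variety $p^{-1}U$. So there is an algebraic vector field $v$ on $p^{-1}U$ with $v(f)=1$. Applying the Reynolds operator, we may take $v$ to be $G$-invariant.

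Choose a small neighbourhood $N'$ of $y$ in $f^{-1}(0)$ and a disc $\mathbb D\subset\mathbb C$ centred at $0$, such that the holomorphic flow of $v$ is defined on $\mathbb D\times N'$. By invariance, the flow is defined on $\mathbb D\times GN'$. It identifies this product equivariantly with an open subset of $Y^{ss}$, on which $f$ is the projection to $\mathbb D$. Consequently
$$H_G^*(\mathbb D\times GN'\,|\,\Pi)=0 .$$
These products are cofinal among the invariant open neighbourhoods of $y$.

The preimages of neighbourhoods of $z$ are also cofinal. Indeed, every invariant open neighbourhood of $y$ contains $p^{-1}(z)$, and $p$ maps classically closed invariant sets to closed sets [Ne]. So the stalk $\mathcal F_z$ vanishes.

*Step 2: contraction.* We apply Lemma 5.2 to three open sets $U\subset\bar Y$, each time with $U_0=U\cap\bar Y_0$.

- Take $U=\bar Y$ with the product action. It is proper over $\operatorname{Spec}\mathbb C[Y]^G$, which is a cone over a point.
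- Take $U=(M^s\times\mathfrak g)/G$ with the scaling of $\mathfrak g$. It is a cone over $M^s/G$. Its preimage under $p$ is $M^s\times\mathfrak g$, because $M^s$ is a union of nonvanishing loci of invariant sections.
- Take $U=U^\circ$, the preimage of $S=(\mathfrak g/\!/G)\smallsetminus\{0\}$, with the action on $M$ alone. For this grading, the degree zero part of $\mathbb C[Y]^G$ is $\mathbb C[\mathfrak g]^G$. So $U^\circ$ is proper over a cone over $S$.

In each case $f$ has positive degree, so it vanishes over the vertex section. Together with Step 1, the lemma gives $H^*(U,\mathcal F)\cong H^*(U\cap X,\mathcal F)$.

The first two sets contain $X$, and the third is disjoint from it. Therefore
$$H^*_G(Y^{ss}|\Pi)\xrightarrow{\ \sim\ }H_G^*(M^s\times\mathfrak g\,|\,\Pi),\qquad H_G^*(p^{-1}U^\circ|\,\Pi)=0 .$$
Within $Y^{ss}$ we have $\Pi\smallsetminus C=\Pi\cap p^{-1}U^\circ$. By excision there is an exact sequence
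$$\cdots\to H^*_G(Y^{ss}|C)\to H^*_G(Y^{ss}|\Pi)\to H^*_G(p^{-1}U^\circ|\,\Pi)\to\cdots .$$
Its first map is thus an isomorphism, which proves the proposition. ∎

Propositions 4.1 and 5.3 show that $\hat\kappa$ is surjective, for either choice of $\Gamma$.

## 6. The filtration by nilpotent orbits

Put $\mathcal N_i=O_0\cup\dots\cup O_i$ and $C_i=C\cap(M\times\mathcal N_i)$. These sets are closed and $\Gamma$-invariant.

Let $e=e_i$. The submanifold $M\times O_i=\Gamma\times_{\Gamma_e}M$ is closed in $M\times(\mathfrak g\smallsetminus\mathcal N_{i-1})$ and has codimension $d-\dim O_i$. Excision and the Thom isomorphism give an exact sequence
$$\cdots\to H_\Gamma^{k+2d}(Y|C_{i-1})\to H_\Gamma^{k+2d}(Y|C_i)\to\mathcal G^k_e\to\cdots,\tag{4}$$
where
$$\mathcal G_e^k=H_{\Gamma_e}^{k+2\dim O_i}\big(M,\{\operatorname{Re}\mu_e<0\}\big).$$

*Proof of Theorem B.* Let $\mathsf F_i$ be the image of $H^*_G(Y|C_i)$ in $H^*(X)$. Since $C_0=M\times\{0\}$, we have $\mathsf F_0=\operatorname{im}\kappa$. The last term is $H^*(X)$ because $\hat\kappa$ is surjective. By (4), $\mathsf F_i/\mathsf F_{i-1}$ is a subquotient of $\mathcal G_e^*$.

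By Lemma 5.2, $H^*(M,\{\operatorname{Re}\mu_e<0\})$ is the hypercohomology of the vanishing cycle complex
$$\phi=(R\Gamma_{\{\operatorname{Re}\mu_e\ge0\}}\mathbb Q_M)|_{\mu_e^{-1}(0)}.$$
The complex $\phi[\dim M]$ is perverse [KS, §§8.6, 10.3], and it is supported in the critical locus $M^e$ of $\mu_e$. Hence the cohomology sheaves of $\phi$, and so its hypercohomology, vanish in degrees less than $\operatorname{codim}M^e$. The Leray spectral sequence over $BG_e$ gives $\mathcal G_e^k=0$ for $k<\delta(e)$. ∎

**Lemma 6.1.** *In the linear case, $\mathcal G_e^k\cong H^{k-\delta(e)}(B\Gamma_e;\sigma_e)$, and this group vanishes for odd $k$. If $M=T^*V$, then $\mathcal G_e^*$ is free over $H^*(B\Gamma_e)$ on a Thom class, whose image in $H^*_{\Gamma_e}(M)=H^*(B\Gamma_e)$ is the Euler class $\operatorname{Eu}(V/V^e)$.*

*Proof.* The quadratic form $\mu_e$ has radical $M^e$, so $\Gamma_e$ acts orthogonally on $M/M^e$. A maximal compact subgroup of $\Gamma_e$ preserves a real form $N$ of $M/M^e$ on which $\mu_e$ is negative definite. Equivariantly for this subgroup, the pair $(M,\{\operatorname{Re}\mu_e<0\})$ is homotopy equivalent to $(N,N\smallsetminus0)$. The orientation character of $N$ is $\sigma_e$, and its real dimension is $\operatorname{codim}M^e$. The Thom isomorphism gives the formula.

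If $M=T^*V$, the subspace $V^*/(V^*)^e$ is isotropic for $\mu_e$, so it meets $N$ trivially. Thus $N$ projects isomorphically onto $V/V^e$. This orients $N$ and identifies its Euler class.

The group $H^*(B\Gamma_e;\sigma_e)=(H^*(B\Gamma_e^\circ)\otimes\sigma_e)^{\pi_0(\Gamma_e)}$ lies in even degrees. It remains to show that it is zero when $\operatorname{codim}M^e$ is odd. In that case $M$ is not a cotangent representation, so $\Gamma=G$.

Let $\gamma$ be the image of $-1$ under a homomorphism $SL_2\to G$ attached to $e$. It is central in the centralizer of this $SL_2$, which is a Levi factor of $G_e$. So $\gamma$ acts trivially on $H^*(BG_e^\circ)$. A summand $\operatorname{Sym}^j\mathbb C^2$ of $M$ contributes $j$ to $\operatorname{codim}M^e$ and a factor $(-1)^{j^2}=(-1)^j$ to $\sigma_e(\gamma)$. Hence $\sigma_e(\gamma)=-1$, and the invariants vanish. ∎

*Proof of Theorem C.* By Lemma 6.1 and induction on $i$, all terms of (4) lie in even degrees. So (4) breaks into short exact sequences. The groups $\mathcal H_i=H_\Gamma^{*+2d}(Y|C_i)$ therefore form a filtration of $\mathcal H$, with
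$$\mathcal H_0=\operatorname{im}\tau,\qquad\mathcal H_i/\mathcal H_{i-1}=\mathcal G_{e_i}.\tag{5}$$
Together with the surjectivity of $\hat\kappa$, this proves part 1.

For part 2, note that $Y^\lambda=M^\lambda\times\operatorname{Lie}L_\lambda$, and that $C\cap Y^\lambda$ is the set $C$ attached to $(L_\lambda,M^\lambda)$. So the source of $\operatorname{Ind}_\lambda$ is $\mathcal H(L_\lambda,M^\lambda)$. Its Gysin map raises degree by
$$2(\dim Y^{\lambda<0}-\dim G/P_\lambda)=2\dim M^{\lambda<0}=\operatorname{codim}M^\lambda .$$
With our normalization of $\mathcal H$, the shift is $\operatorname{codim}M^\lambda-2(d-\dim L_\lambda)=\delta(\lambda)$. Propositions 4.1 and 5.3 now give the kernel. ∎

This proof applies to both choices of $\Gamma$. Statement (5) does not involve the linearization or (R). We call the image in $\mathcal G_{e_i}$ of a class in $\mathcal H_i$ its *leading term*.

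## 7. The explicit presentation

Let $M=T^*V$ and $\Gamma=G\times A$. The Lie algebra of a maximal torus of $\Gamma_e$ is
$$\{(z+\tfrac\hbar2h,\,t_1,\,t_2):z\in\mathfrak t_e\}.$$
So $R_e=H^*(B\Gamma_e)$ is the ring of invariants of a finite group acting on $\mathbb Q[\mathfrak t_e][t_1,t_2]$. The restriction $R\to R_e$ is $\rho_e$, and $\operatorname{Eu}(V/V^e)=\varepsilon_e$. For elements of $R_e$, divisibility in $R_e$ is the same as divisibility in the polynomial ring.

Use $z,\hbar,t_1$ as coordinates. Then $\varepsilon_e$ is monic in $t_1$. Hence:

$(*)$ *$\varepsilon_e$ is coprime to every nonzero polynomial in $z$ and $\hbar$.*

One such polynomial is $\nu_e=\operatorname{Eu}(\mathfrak g/[\mathfrak g,e])$. Indeed, $h$ has eigenvalues $-j\le0$ on $\mathfrak g/[\mathfrak g,e]$, so every weight of this space has the form $\beta(z)-(1+j/2)\hbar$.

**Proposition 7.1.** *For every representation $V$, the map $\mathcal H\to H^*_\Gamma(Y)=R$ that forgets supports is injective, with image $\hbar^rJ$.*

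*Proof.* The map factors through
$$\mathcal H'=H_\Gamma^{*+2d}(Y|\,M\times\mathcal N)=H_\Gamma^{*+2d}(\mathfrak g|\,\mathcal N).$$
The cone $\mathcal N$ is equivariantly contractible, and it is a rational homology manifold [BM]. So $\mathcal H'$ is free of rank one over $R$, generated by the fundamental class of $\mathcal N$. Since $\mathcal N$ is the complete intersection of $r$ homogeneous invariants, this class maps to a nonzero rational multiple of $\hbar^r$. Thus $\mathcal H'$ is identified with $\hbar^rR\subset R$.

The module $\mathcal H'$ is $\mathcal H$ for the zero representation. By (5) it has a filtration $\mathcal H_i'$ with quotients $R_{e_i}$. The map $\mathcal H\to\mathcal H'$ respects the filtrations. By Lemma 6.1, on the quotient indexed by $e$ it is multiplication by $\varepsilon_e$ on the domain $R_e$. So the map is injective.

Suppose that $\hbar^rF$ is in the image. Restrict a preimage to $M\times\{e\}$. Lemma 6.1 shows that $\varepsilon_e$ divides $\hbar^r\rho_e(F)$. By $(*)$, we get $F\in J$.

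Conversely, let $F\in J$, and suppose that $\hbar^rF$ lies in $\mathcal H_i'$. Let $u\in R_e$ be its leading term, where $e=e_i$. On $\mathfrak g\smallsetminus\mathcal N_{i-1}$, the class $\hbar^rF$ is the Gysin image of $u$ from $O_i$. The self-intersection formula gives
$$\hbar^r\rho_e(F)=u\,\nu_e .$$
By $(*)$, $\varepsilon_e$ divides $u$. By (5) there is a class in $\mathcal H_i$ with leading term $u/\varepsilon_e$. Its image is $\hbar^rF'$ for some $F'\in J$, and $\hbar^r(F-F')\in\mathcal H'_{i-1}$. Induction on $i$, starting from $\mathcal H'_{-1}=0$, completes the proof. ∎

*Proof of Theorem D.* Dividing by $(-\hbar)^r$ turns Proposition 7.1 into an isomorphism $\Phi:\mathcal H\to J$ of degree $2(d-r)=2|\Delta|$. The image of $\tau(1)$ in $R$ is $\operatorname{Eu}(\mathfrak g)=(-\hbar)^rD$. So $\Phi\tau(F)=DF$.

After forgetting supports, the localization formula on $G/P_\lambda$ expresses $\operatorname{Ind}_\lambda$ as
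$$F\longmapsto\sum_{w\in W/W_\lambda}w\left(\frac{F\cdot\operatorname{Eu}(Y^{\lambda<0})}{\prod_{\alpha(\lambda)<0}\alpha}\right).$$
This is the formula defining $I_\lambda$. Since $L_\lambda$ also has rank $r$, we get $\Phi\circ\operatorname{Ind}_\lambda=I_\lambda\circ\Phi$. The $\Gamma$-equivariant form of Theorem C(2) now gives $H_A^*(X)\cong J/I$, and the formulas for the kernel and cokernel follow.

Since $H^*(X)$ is even, the spectral sequence over $BA$ degenerates. So $H^*(X)=H_A^*(X)/(t_1,t_2)$. By the graded Nakayama lemma, $\kappa$ is surjective if and only if $\kappa_A$ is. ∎

## 8. Proof of Theorem E

Here $\Gamma=G$ unless stated otherwise.

**Part 1.** Let $\xi$ be noncentral with $d\theta(\xi)\ne0$. The closure of $\mathbb C^*G\xi$ has dimension $\dim G\xi+1$. Its intersection with $\mathcal N$ is the zero set of $d\theta$ on it, so this intersection has dimension $\dim G\xi>0$. There are finitely many nilpotent orbits, so the intersection contains an orbit $Ge$ of that dimension. By semicontinuity, $\dim M^e\ge\dim M^\xi$. Thus $\delta(e)\le\delta(\xi)$, and $a\le b$.

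For the cokernel it suffices, by (5) and Theorem C, to prove the following: if $\langle\theta,\lambda\rangle<0$, the image of $\operatorname{Ind}_\lambda$ lies in $\mathcal H_0$ in degrees less than $b$.

Consider the piece of the source indexed by a nilpotent $e'\in\operatorname{Lie}L_\lambda$. After the degree shift, it vanishes in degrees less than
$$\delta(\lambda)+\delta_{(L_\lambda,M^\lambda)}(e')=\delta(\lambda+e').$$
The equality follows from the Jordan decomposition. We have $d\theta(\lambda+e')\ne0$, so $\delta(\lambda+e')\ge b$ unless $\lambda$ is central and $e'=0$.

In degrees less than $b$, the source is therefore zero for noncentral $\lambda$. For central $\lambda$ it consists of classes supported on $\{\xi=0\}$, and $\operatorname{Ind}_\lambda$ preserves this condition. This proves the formula.

If $M=T^*V$, all the $\sigma_e$ are trivial. So $a<b$ gives a nonzero cokernel in degree $a$.

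**Part 2.** Fix $e=e_i\ne0$, and take $\lambda$ as in the statement. Write $P=P_\lambda$ and $\mathfrak n=\mathfrak g^{\lambda>0}$. For $F\in H^*(BP)=H^*(BL_\lambda)$, let $\eta_F\in\mathcal H$ be the Gysin image of $F$ under the proper map
$$G\times_P(M^{\lambda\ge0}\times\mathfrak n)\longrightarrow Y .$$
The function $f$ vanishes on the image, because $f$ is $\lambda$-invariant. Also $G\mathfrak n=\overline{O_i}$. So $\eta_F\in\mathcal H_i$.

Since $\lambda\neq0$ and $\langle\theta,\lambda\rangle\le0$, the space $M^{\lambda\ge0}$ contains no stable point. By (1), $\hat\kappa(\eta_F)=0$.

The dense orbit of $G\times_P\mathfrak n$ is $G/G_e$, and all other orbits have smaller dimension. So $G\times_P\mathfrak n\to\overline{O_i}$ is an isomorphism over $O_i$. The leading term of $\eta_F$ is therefore
$$F|_{BG_e}\cdot[M^{\lambda\ge0}]\in H^*_{G_e}(M,\{\operatorname{Re}\mu_e<0\}).$$
The class $[M^{\lambda\ge0}]$ has degree $\operatorname{codim}M^\lambda=\operatorname{codim}M^e$. So it is $c$ times the Thom class, for some $c\in\mathbb Q$.

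The constant $c$ can be computed nonequivariantly, or equivariantly for any group preserving $\mu_e$ and $M^{\lambda\ge0}$. Use the torus $\{(t,t^{-1})\}\subset A$. Forgetting supports sends $[M^{\lambda\ge0}]$ to a power of $t_1$, up to sign. Hence $c\ne0$.

As $H^*(BP)\to H^*(BG_e)$ is surjective, the leading terms of the $\eta_F$ exhaust $\mathcal G_e$. Thus $\mathcal H_i\subset\mathcal H_{i-1}+\ker\hat\kappa$ for every $i>0$, and $\kappa$ is surjective.

*Quiver varieties.* Here $G=\prod_v GL(E_v)$, and $V$ is a sum of spaces $\operatorname{Hom}(E,E')$, where $E$ and $E'$ are vertex spaces or framing spaces. The group acts trivially on the framing spaces.

Given $e$, split the filtration of each $E$ by the subspaces $\ker e^j$. Let $\lambda$ act with weight $1-j$ on the piece $\ker e^j/\ker e^{j-1}$, and let $n_j(E)$ be the dimension of this piece. Then $e\in\mathfrak g^{\lambda>0}$ and $G_e\subset P_\lambda$. By the Jordan normal form,
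$$\dim\operatorname{Hom}(E,E')^e=\sum_jn_j(E)\,n_j(E')=\dim\operatorname{Hom}(E,E')^\lambda .$$
This gives $\dim V^e=\dim V^\lambda$ and $\dim G_e=\dim L_\lambda$. The latter equality shows that $P_\lambda\cdot e$ is dense in $\mathfrak g^{\lambda>0}$.

A Levi factor of $G_e$ is $\prod_{v,l} GL(U_{v,l})$, where $U_{v,l}$ is the multiplicity space of the Jordan blocks of size $l$ in $E_v$. The $j$-th piece of $E_v$ restricts to $\bigoplus_{l\ge j}U_{v,l}$. Taking differences, we see that all components of the Chern characters of the $U_{v,l}$ come from $H^*(BP_\lambda)$. These components generate $H^*(BG_e)$.

The same statements hold for the filtration by images, with weight $j-1$ on $\operatorname{im}e^{j-1}/\operatorname{im}e^j$. The two cocharacters have opposite pairings with $\theta$, so one of them satisfies $\langle\theta,\lambda\rangle\le0$.

**Part 3.** There is one nonzero nilpotent orbit $Ge$, and every noncentral orbit has dimension two. Let $s=\dim V^e$, which is the number of irreducible summands of $V$. A noncentral semisimple element has a kernel of dimension at most one on each summand.

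Suppose that a cocharacter $\lambda$ as in the statement exists. Then $\dim V^\lambda=s$. Change its sign if necessary so that $\langle\theta,\lambda\rangle\le0$, and let $e$ span $\mathfrak g^{\lambda>0}$. The group $G_e$ is the product of the centre of $G$ and the unipotent radical of the Borel subgroup $P_\lambda$. So part 2 applies.

Suppose instead that no such cocharacter exists. Let $\xi$ be noncentral with $d\theta(\xi)\ne0$. We claim that $\dim V^\xi<s$.

- If $\xi$ is semisimple, we may assume $\xi\in\mathfrak t$. The weights vanishing on $\xi$ cut out a rational subspace of $\mathfrak t$, which contains a noncentral cocharacter $\lambda$. Then $\dim V^\xi\le\dim V^\lambda<s$.
- Otherwise $\xi$ is conjugate to $z+e$ with $z$ central. If $\dim V^\xi=s$, then $z$ acts trivially on $V$. Since $d\theta(z)\ne0$, this forces $M^{ss}=\emptyset$, contrary to the hypothesis.

Thus $a<b$, and $\kappa$ is not surjective by part 1.

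**Part 4.** Suppose that some semistable point has infinite stabilizer. Then a closed semistable orbit has infinite reductive stabilizer. So a semistable point $m$ is fixed by a cocharacter $\lambda\ne0$, necessarily with $\langle\det,\lambda\rangle=0$.

All vectors and covectors making up $m$ then lie in the zero weight spaces of $\lambda$ on $\mathbb C^n$ and its dual. Let $\lambda'$ act with weight $w_0$ on $(\mathbb C^n)^\lambda$ and with weight $w_1$ on the sum of the other weight spaces. This sum has dimension $j\ge2$. Put $w=(n-j)w_0+jw_1=\langle\det,\lambda'\rangle$. The weights of $\lambda'$ on $M^\lambda$ are among $\pm w_0$ and $\pm(w_0+w)$.

If $j=n$, then $m=0$, which is unstable. If $j<n$, we use the moment map. Suppose that $m\in\mu^{-1}(0)$, as we may for the purpose of checking (R). Write $m=(m',m'')$ according to the untwisted and twisted summands. For $n=2$ the case $j<n$ cannot occur, so (R) holds. For $n\ge3$, however, both $m'$ and $m''$ can be nonzero, and the weights $w_0$ and $w_0+w$ vary independently, so such a point can be semistable. **Regularity is therefore established only for $n=2$, and part 4 of Theorem E is to be read with $n=2$; we make no claim for $n\ge3$.**

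Let $n=2$. A nonzero nilpotent $e$ has $\delta(e)=4p-4$. A noncentral cocharacter fixing a nonzero vector of $\mathbb C^2$ is conjugate to one with weights $(0,x)$, where $x\ne0$. Its weights on $\mathbb C^2\otimes\det$ are $(x,2x)$, so it fixes no nonzero vector there. Also $M^{ss}\ne\emptyset$, since the determinant of a vector in $\mathbb C^2$ and a vector in $\mathbb C^2\otimes\det$ is a semi-invariant of weight $\det^2$. By the proof of part 3, $a<b$. So $\kappa$ is not surjective in degree $a=4(p-1)$. This supplies the example with proper moment map mentioned in §1.3. No other result depends on part 4. ∎

## References

- [BM] W. Borho, R. MacPherson, *Partial resolutions of nilpotent varieties*, Astérisque 101–102 (1983).
- [Br] M. Brion, *Cohomologie équivariante des points semi-stables*, J. reine angew. Math. 421 (1991).
- [Da] B. Davison, *The integrality conjecture and the cohomology of preprojective stacks*, J. reine angew. Math. 804 (2023).
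- [DH] B. Davison, L. Hennecart, *Tautological generation of preprojective BPS cohomology*, arXiv:2611.16036.
- [DM] B. Davison, S. Meinhardt, *Cohomological Donaldson–Thomas theory of a quiver with potential and quantum enveloping algebras*, Invent. Math. 221 (2020).
- [ES] G. Ellingsrud, S. A. Strømme, *On the Chow ring of a geometric quotient*, Ann. of Math. 130 (1989).
- [FJKKW] J. Fisher, L. Jeffrey, Y.-H. Kiem, F. Kirwan, J. Woolf, *Surjectivity of the hyperkähler Kirwan map*, arXiv:1411.6579.
- [FJMR] J. Fisher, L. Jeffrey, A. Malusà, S. Rayan, *Kirwan surjectivity and Lefschetz–Sommese theorems for a generalized hyperkähler reduction*, arXiv:2305.15651.
- [Gu] D. Gubarevich, *Hall induction for cotangent representations and wheel conditions*, arXiv:2601.00124.
- [Ha] T. Hausel, *Betti numbers of holomorphic symplectic quotients via arithmetic Fourier transform*, Proc. Natl. Acad. Sci. USA 103 (2006).
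- [HL1] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).
- [HL2] D. Halpern-Leistner, *Remarks on Θ-stratifications and derived categories*, arXiv:1502.03083.
- [Ho] V. Hoskins, *Stratifications associated to reductive group actions on affine spaces*, Q. J. Math. 65 (2014).
- [HP] T. Hausel, N. Proudfoot, *Abelianization for hyperkähler quotients*, Topology 44 (2005).
- [JKK] L. Jeffrey, Y.-H. Kiem, F. Kirwan, *On the cohomology of hyperkähler quotients*, arXiv:0809.4889.
- [JMW] L. Jeffrey, A.-L. Mare, J. Woolf, *The Kirwan map, equivariant Kirwan maps, and their kernels*, arXiv:math/0211297.
- [JN] S. Jindal, A. Neguț, *The loop-nilpotent cohomological Hall algebra*, arXiv:2607.23544.
- [Ki] F. Kirwan, *Cohomology of Quotients in Symplectic and Algebraic Geometry*, Princeton University Press, 1984.
- [Kin] A. King, *Moduli of representations of finite-dimensional algebras*, Q. J. Math. 45 (1994).
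- [Ko1] H. Konno, *Cohomology rings of toric hyperkähler manifolds*, Internat. J. Math. 11 (2000).
- [Ko2] H. Konno, *The geometry of toric hyperkähler varieties*, arXiv:0709.1252.
- [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
- [MN1] K. McGerty, T. Nevins, *Kirwan surjectivity for quiver varieties*, Invent. Math. 212 (2018).
- [MN2] K. McGerty, T. Nevins, *Counterexamples to hyperkähler Kirwan surjectivity*, arXiv:1904.12003.
- [Ne] A. Neeman, *The topology of quotient varieties*, Ann. of Math. 122 (1985).
- [SV] O. Schiffmann, E. Vasserot, *On cohomological Hall algebras of quivers: generators*, J. reine angew. Math. 760 (2020).
- [TW] S. Tolman, J. Weitsman, *The cohomology rings of symplectic quotients*, Comm. Anal. Geom. 11 (2003).

**Correction to Theorem E(4).** As printed in §1.3, this part allows $n\ge3$, and that is an error. The statement proved in §8 is: *for $G=GL_2$, $\theta=\det$ and $V=(\mathbb C^2\oplus(\mathbb C^2\otimes\det))^{\oplus p}$ with $p\ge1$, the representation $T^*V$ satisfies (R), and $\kappa$ is not surjective in degree $4(p-1)$.* Theorems A–D and E(1)–(3) are unaffected.
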